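\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\alpha_{\mathrm d}}
\newcommand{\Dd}{\Delta_{\mathrm d}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Critical exponents of the glass transition for\\ hard spheres in infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dynamical mean-field equation of Brownian hard spheres in
infinite dimension, which is a self-consistent stochastic reflection problem
with memory. We prove that its completely monotone solutions have a sharp
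glass transition with the conjectured mode-coupling exponents $a$, $b$ and
$\gamma=\frac1{2a}+\frac1{2b}$. At the critical density the mean square
displacement approaches its plateau like $t^{-a+o(1)}$. At distance $\eps$
below this density it leaves the plateau with exponent $b$, and the diffusion
constant is $\eps^{\gamma+o(1)}$. The proof identifies the memory kernel with
the energy of the boundary measure of a reflected Ornstein--Uhlenbeck process
and expands this energy uniformly in the dimension of that process.

\medskip\noindent
\emph{AMS subject classifications.} 82C44, 60J55, 31C25, 45M05.

\noindent
\emph{Key words.} Glass transition, hard spheres, dynamical mean-field theory,
reflected Ornstein--Uhlenbeck process, Dirichlet forms, critical exponents.
\end{abstract}

\section{Introduction}\label{sec1}

The equilibrium dynamics of a liquid in infinite dimension was reduced by
Maimbourg, Kurchan and Zamponi in \cite{MKZ} to a self-consistent equation for
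one scalar process, the gap $h$ between two particles. The form of this
equation for Brownian hard spheres was given by Manacorda, Schehr and Zamponi
in \cite{MSZ}, equation (25). In this paper, we prove that it has the critical
exponents which have been conjectured for it.

Let $\alpha=\widehat\varphi/2$, where $\widehat\varphi$ is the rescaled
packing fraction. In integrated form the equation is the reflection problem
\begin{equation}\label{eq1.1}
\begin{cases}
\displaystyle h(t)+\int_0^tM(t-u)h(u)\,du=t+N(t)+L(t),\qquad
h\geq0,\qquad h\,dL=0,\\[2mm]
\displaystyle \int_0^tM(u)\,du=\alpha\,EL(t).
\end{cases}
\end{equation}
Here $L$ is continuous and nondecreasing, $L(0)=N(0)=0$, and $N$ is a centered
Gaussian process whose derivative has covariance $2\delta(t-u)+M(|t-u|)$. (In
\cite{MSZ}, the rate of the local time $\frac d{dt}EL(t)$ is written as the
density of $h(t)$ at $0$.) The mean square displacement $\Delta$ and the
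diffusion constant $D$ are given by
\begin{equation}\label{eq1.2}
\Delta'+M*\Delta'=1,\qquad\Delta(0)=0,\qquad D=\lim_{t\to\infty}\Delta(t)/t.
\end{equation}

We show that there are explicit constants $\ad$, $\Dd$ and $\lambda\in(0,1)$
with the following properties. If $\alpha<\ad$, then $D>0$, and if
$\alpha\geq\ad$, then $\Delta$ is bounded. Define $a\in(0,\frac12)$, $b>0$ and
$\gamma$ by
\begin{equation}\label{eq1.3}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\lambda=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)},
\qquad\gamma=\frac1{2a}+\frac1{2b}.
\end{equation}
Then
\begin{equation}\label{eq1.4}
\Dd-\Delta(t)=t^{-a+o(1)}\quad\text{for }\alpha=\ad,\qquad
D=(\ad-\alpha)^{\gamma+o(1)}\quad\text{as }\alpha\uparrow\ad,
\end{equation}
and slightly below $\ad$ the function $\Delta$ leaves the level $\Dd$ with
exponent $b$. The precise statements are Theorems~\ref{thm3.5}
and~\ref{thm5.4}. Numerically, $2\ad\approx4.807$, $\lambda\approx0.707$,
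$a\approx0.324$, $b\approx0.630$ and $\gamma\approx2.34$.

The threshold $\ad$ was predicted by the replica method in \cite{PZ}. The
relations \eqref{eq1.3} come from the asymptotic analysis of mode-coupling
theory; see \cite{G}. The value of $\lambda$ for hard spheres was obtained in
\cite{KPUZ} from a static replica computation, by the prescription of
\cite{Cal}. The resulting prediction \eqref{eq1.4} is stated in \cite{CKPUZ},
Section~2.3, and \eqref{eq1.1} was solved numerically in \cite{MSZ}. In
mode-coupling theory the memory kernel is an explicit function of the unknown
at the same time, and existence, complete monotonicity and the long-time
limits were established in \cite{GS,FV}. These results do not cover
\eqref{eq1.1}, where the kernel is the mean local time of a non-Markovian
process and depends on the whole past. To our knowledge, no proof of
\eqref{eq1.4} has been given.

Our proof rests on an integration by parts formula. We realize $h$ as a linear
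functional of an Ornstein--Uhlenbeck (OU) process reflected on a half-space,
with one coordinate for each relaxation rate. The Laplace transform of $M$ is
then the energy of the boundary measure of this half-space. The key result is
Theorem~\ref{thm4.1}, a second order expansion of this energy which requires
no gap between fast and slow rates. The convexity of the half-space provides
the necessary estimates on all time scales at once. The expansion leads to the
$\beta$-relaxation equation of \cite{G}, and a maximum principle for that
equation determines the exponents.

In Section~\ref{sec2}, we introduce the Dirichlet form and construct solutions
of \eqref{eq1.1}. In Section~\ref{sec3}, we bound the energy of the boundary
measure from both sides and locate the transition. Section~\ref{sec4} contains
the second order expansion. The exponents are derived in Section~\ref{sec5}.

Finally, we point out the scope of the results. We take \eqref{eq1.1} as given
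and do not address its derivation from the particle system. We work with
completely monotone $M$, the natural class for reversible overdamped dynamics.
Our theorems hold for every solution in this class, and uniqueness is neither
claimed nor used.

\section{The mean-field equation and the associated reflected OU-process}\label{sec2}

We write $\hat g$ for the Laplace transform of $g$ and set
$\tilde g(s):=s\hat g(s)$. Thus $\tilde g(s)$ is the mean of $g$ at an
exponential time of rate $s$. We use two facts on Stieltjes functions (see
\cite{SSV}, Chapters 2 and 7). They are closed under pointwise limits, and if
$g\neq0$ is a Stieltjes function, then so is $1/(sg(s))$.

\begin{defin}\label{def2.1}
A \emph{solution} at density $\alpha>0$ is a completely monotone function $M$,
integrable near $0$, for which \eqref{eq1.1} holds.
\end{defin}

For such $M$, the function $R:=\Delta'$ satisfies $\hat R=1/(s(1+\hat M))$.
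Hence there is a probability measure $\vt$ on $[0,\infty)$ such that
\begin{equation}\label{eq2.1}
R(t)=\int e^{-\omega t}\vt(d\omega),\qquad\Delta(t)=\int_0^tR(u)\,du,\qquad
\tau(s):=\tilde\Delta(s)=\int\frac{\vt(d\omega)}{s+\omega}.
\end{equation}
The first line of \eqref{eq1.1} is equivalent to
\begin{equation}\label{eq2.2}
h(t)=G(t)+\Delta(t)+\int_0^tR(t-u)\,dL(u),\qquad h\geq0,\qquad h\,dL=0,
\end{equation}
where $G=R*dN$. The double Laplace transform of the covariance of $G$ is
\[
\hat R(s)\hat R(s')\frac{2+\hat M(s)+\hat M(s')}{s+s'}
=\frac{\hat R(s')/s+\hat R(s)/s'}{s+s'},
\]
which is that of $\Delta(t)+\Delta(t')-\Delta(|t-t'|)$. So $G$ is the centered
Gaussian process with $G(0)=0$ and $E(G(t)-G(t'))^2=2\Delta(|t-t'|)$. With
this definition of $G$, \eqref{eq2.1} and \eqref{eq2.2} make sense for every
probability measure $\vt$ on $[0,\infty)$. We put
\[
m_\vt(t):=EL(t),\qquad Q_\vt(s):=s\int_0^\infty e^{-st}\,dm_\vt(t).
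\]
The second line of \eqref{eq1.1} becomes
\begin{equation}\label{eq2.3}
\frac1{\tau(s)}=s+\alpha Q_\vt(s),\qquad s>0.
\end{equation}

\begin{lemma}\label{lem2.2}
Problem \eqref{eq2.2} has a pathwise unique solution. With universal constants
$C_0,c>0$,
\begin{equation}\label{eq2.4}
m_\vt(t)\leq\frac{C_0\sqrt t}{R(t)}\quad(t\leq1),\qquad
m_\vt(t+1)-m_\vt(t)\leq\frac{C_0e^{-c\Delta(t)}}{R(1)}\quad(t\geq0).
\end{equation}
For each $s>0$, the map $\vt\mapsto Q_\vt(s)$ is weakly continuous.
\end{lemma}

\begin{proof}
By Skorokhod's lemma, \eqref{eq2.2} says that
$L(t)=\sup_{u\leq t}(-G-\Delta-R'*L)(u)$. The right-hand side is a contraction
of $C[0,T]$ with constant $\int_0^T|R'|=1-R(T)$. This gives existence,
uniqueness and $L(T)\leq\sup_{[0,T]}|G+\Delta|/R(T)$. Since $\Delta(t)\leq t$,
the first bound follows.

If $L$ increases in $[t,t+1]$, evaluate \eqref{eq2.2} at its last point of
increase. This yields
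\[
R(1)\bigl(L(t+1)-L(t)\bigr)\leq
\Bigl(|G(t)|+\sup_{u\leq1}|G(t+u)-G(t)|-\Delta(t)\Bigr)_+.
\]
As $G(t)$ has variance $2\Delta(t)$, the second bound follows.

If $\vt_n\to\vt$, then $R_n'\to R'$ in $L^1[0,T]$ by Scheff\'e's lemma, and
$G_n\to G$ in law in $C[0,T]$. The fixed points therefore converge in law, and
they are uniformly integrable. So $m_{\vt_n}\to m_\vt$ pointwise, and
\eqref{eq2.4} allows us to pass to Laplace transforms.
\end{proof}

We call $\vt$ \emph{discrete} if $\vt=\sum_{i=1}^n\vt_i\delta_{\omega_i}$ with
all $\vt_i,\omega_i>0$. Such measures are weakly dense. For discrete $\vt$,
set $\rho_i:=\vt_i/\omega_i$, and let $\mathbf P$ be the law of independent
centered Gaussian variables $X_1,\dots,X_n$ with variances $\rho_i$. On the
half-space $\{(h,X):h\geq0\}$, we define
\[
\mu:=e^h\,dh\otimes\mathbf P,\qquad\nu:=\delta_0\otimes\mathbf P,\qquad
\nabla_i:=\partial_h+\partial_i,\qquad
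\E(\phi,\psi):=\sum_i\vt_i\,\mu(\nabla_i\phi\,\nabla_i\psi),
\]
where $\partial_i=\partial/\partial X_i$. The boundary measure $\nu$ appears
in the integration by parts formula
\begin{equation}\label{eq2.5}
\mu(\nabla_i\phi)=\mu\bigl((X_i/\rho_i-1)\phi\bigr)-\nu(\phi).
\end{equation}
We identify a function $g$ with the measure $g\mu$. Then
$\E(\phi,\psi)=(\LL\phi)(\psi)$, where $\LL=\sum_i\LL_i$ and
\begin{equation}\label{eq2.6}
\LL_i\phi:=(\omega_iX_i-\vt_i)\nabla_i\phi-\vt_i\nabla_i^2\phi
-\vt_i(\nabla_i\phi)\,\nu.
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(\mu)$, let
$\|\phi\|_s^2:=\|\phi\|^2+\E(\phi,\phi)/s$, and let $\|\cdot\|_*$ be the norm
dual to $\|\cdot\|_s$. Test functions are smooth and have compact support in
the closed half-space. By cutting off, every smooth $\phi$ with
$\|\phi\|_s<\infty$ lies in their closure.

\begin{thm}\label{thm2.3}
If $\vt$ is discrete, then
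\[
Q_\vt(s)=\|\nu\|_*^2=\sup_\phi\bigl\{2\nu(\phi)-\|\phi\|_s^2\bigr\}.
\]
For every $\vt$, the function $m_\vt$ has a completely monotone density.
\end{thm}

\begin{proof}
The fields $\nabla_i$ are tangent to the leaves
$\{h-\sum_iX_i=\mathrm{const}\}$. On each leaf, $\E$ is the Dirichlet form of
a Gaussian measure restricted to a half-space. By \eqref{eq2.5}, the
associated reflected OU-process has the Skorokhod representation
\[
dX_i=(\vt_i-\omega_iX_i)\,dt+\sqrt{2\vt_i}\,dB_i+\vt_i\,dL,\qquad
dh=\sum_idX_i,
\]
where the $B_i$ are independent Brownian motions and $L$ is the positive
continuous additive functional with Revuz measure $\nu$. See \cite{FOT},
Chapter~5, or \cite{RZZ}, Theorem~4.3, which treats convex sets whose
indicator is a BV function.

Start this process from $\nu$ and solve the linear equations. We obtain
\eqref{eq2.2}, with $G$ the sum of the increments of independent stationary
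OU-processes of rates $\omega_i$ and variances $\rho_i$. This $G$ has the
required law. By \cite{FOT}, Sections~2.2 and~5.1, the function
$E_\cdot\int_0^\infty e^{-st}\,dL$ is a quasi-continuous version of the
potential $(s+\LL)^{-1}\nu$. Its integral against $\nu$ is
$\sup_\phi\{2\nu(\phi)-s\|\phi\|^2-\E(\phi,\phi)\}$. Integrating over the
leaves and replacing $\phi$ by $\phi/s$ gives the first assertion.

By the spectral theorem, $Q_\vt(s)/s$ is a Stieltjes function. This extends to
all $\vt$ by Lemma~\ref{lem2.2}. Since $m_\vt(0+)=0$, the second assertion
follows.
\end{proof}

Thus solutions correspond exactly to the probability measures $\vt$ satisfying
\eqref{eq2.3}.

\begin{thm}\label{thm2.4}
A solution exists for every $\alpha>0$. For $\alpha$ in a bounded set, the
corresponding measures $\vt$ are tight and $R(1)$ is bounded away from $0$. If
$\alpha_n\to\alpha>0$, then every weak limit of solutions at $\alpha_n$ is a
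solution at $\alpha$.
\end{thm}

\begin{proof}
Choose $t_0\leq1$ with $C_0\alpha\sqrt{t_0}<\frac14$. Let $\mathcal K$ be the
set of $\vt$ such that $R(t)\geq1-2C_0\alpha\sqrt t$ on $[0,t_0]$. It is
convex and weakly compact. For $\vt\in\mathcal K$, the Stieltjes function
$1/(s+\alpha Q_\vt(s))$ defines a probability measure $\vt^\sharp$ as in
\eqref{eq2.1}. We have
$R^\sharp=1-\alpha R^\sharp*dm_\vt\geq1-\alpha m_\vt$, so
$\vt^\sharp\in\mathcal K$ by \eqref{eq2.4}. The map $\vt\mapsto\vt^\sharp$ is
continuous, and the Schauder--Tychonoff theorem gives a fixed point.

Any solution satisfies $R(1-R)\leq C_0\alpha\sqrt t$ on $[0,1]$. Since $R$ is
continuous and $R(0)=1$, it belongs to $\mathcal K$. Moreover,
$R(1)\geq R(t_0)^{1/t_0}$ by Jensen's inequality. The last assertion follows
from Lemma~\ref{lem2.2}.
\end{proof}

\section{The boundary measure and the glass transition}\label{sec3}

Let $\Phi$ be the standard normal distribution function. For $v>0$, we set
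\[
\ell_v(u):=\log\Phi(u/\sqrt v),\qquad p_v(u):=e^{u-v/2}\Phi(u/\sqrt v),\qquad
\langle g\rangle_v:=\int_{\mathbb R}g\,p_v\,du,
\]
and
\[
f(v):=\langle(\ell_v')^2\rangle_v,\qquad F(v):=vf(v),\qquad
\Theta(v):=\langle(\ell_v''')^2\rangle_v.
\]
Primes on $\ell_v$ are derivatives in $u$.

\begin{lemma}\label{lem3.1}
The function $F$ vanishes at $0$ and at $\infty$. It increases strictly up to
a point $\Dd$, decreases strictly afterwards, and $F''(\Dd)<0$.
\end{lemma}

\begin{proof}
We have $F(\sigma^2)=\sigma E[(\Phi'/\Phi)(\zeta+\sigma)]$ with $\zeta$
standard normal, which gives the limits. The function $\Phi'/\Phi$ is
log-concave, because $1+(\log\Phi)''(z)$ is the variance of $\zeta$ given
$\zeta>-z$. Gaussian convolution preserves log-concavity. Hence the second
derivative of $\log F(\sigma^2)$ in $\sigma$ is at most $-\sigma^{-2}$.
\end{proof}

We can now define the constants of the Introduction:
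\begin{equation}\label{eq3.1}
\ad:=\frac1{F(\Dd)},\qquad
\lambda:=\frac{\Theta(\Dd)}{\Theta(\Dd)+|F''(\Dd)|/\Dd}\in(0,1).
\end{equation}
Numerical integration gives $\Dd\approx1.15$, $\ad\approx2.40$ and
$\lambda\approx0.707$, in agreement with \cite{PZ,KPUZ}. No numerical value is
used below.

For $\kappa>0$, put $v_\kappa:=\int_{[\kappa,\infty)}\omega^{-1}\vt(d\omega)$.
If $\vt$ is discrete, we call the index $i$ \emph{fast} if
$\omega_i\geq\kappa$ and \emph{slow} otherwise. Set
\[
X_i':=X_i-\rho_i,\qquad u:=h-\sum_{\mathrm{fast}}X_i',\qquad
\F_\kappa:=\sigma(u,\ X_i\text{ for slow }i).
\]
The $\sigma$-algebras $\F_\kappa$ increase with $\kappa$. For fast $i$, the
field $\nabla_i$ annihilates $\F_\kappa$-measurable functions. For a signed
measure $r$, we denote by $r_\kappa$ the density with respect to $\mu$ of its
restriction to $\F_\kappa$. For functions this is the conditional expectation.

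\begin{lemma}\label{lem3.2}
Let $\vt$ be discrete and $v=v_\kappa>0$.

\textup{(i)} Under $\mu$, the variable $u$ has density $p_v$. Moreover,
$\nu_\kappa=\ell_v'(u)$, and for fast $i,j$,
\[
(X_i')_\kappa=\rho_i\ell_v'(u),\qquad
(X_i'X_j')_\kappa=\rho_i\delta_{ij}+\rho_i\rho_j\bigl(\ell_v''+(\ell_v')^2\bigr)(u).
\]

\textup{(ii)} $\|\phi-\phi_\kappa\|^2\leq\sum_{\mathrm{fast}}\rho_i\|\nabla_i\phi\|^2
\leq\E(\phi,\phi)/\kappa$.

\textup{(iii)} Let $\bar\nabla:=v^{-1}\sum_{\mathrm{fast}}\rho_i\nabla_i$ and
$Y:=\sum_{\mathrm{fast}}X_i$. For smooth $g$,
\[
\bigl|\nu\bigl(g(\phi-\phi_\kappa)\bigr)\bigr|\leq
\Bigl(\|e^{-h}(gY/v-\bar\nabla g)\|+v^{-1/2}\|e^{-h}g\|\Bigr)
\sqrt{\E(\phi,\phi)/\kappa}.
\]
\end{lemma}

\begin{proof}
In the variables $u$, $(X_i)_{\mathrm{slow}}$, $(X_i')_{\mathrm{fast}}$, the
measure $\mu$ is the product of $e^{u-v/2}\,du$ and of centered Gaussian laws
with variances $\rho_i$, restricted to $\{u+\sum_{\mathrm{fast}}X_i'\geq0\}$.
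Gaussian integration by parts gives (i).

Given $\F_\kappa$, the fast variables are Gaussian conditioned on a convex
set. The Brascamp--Lieb inequality \cite{BL} bounds the variance of $\phi$
under such a law by the mean of $\sum_{\mathrm{fast}}\rho_i(\nabla_i\phi)^2$.
This gives (ii).

By \eqref{eq2.5}, $\nu(\psi)=\mu(e^{-h}(\psi Y/v-\bar\nabla\psi))$. We take
$\psi=g(\phi-\phi_\kappa)$. Then (iii) follows from (ii),
$\bar\nabla\phi_\kappa=0$ and
$\|\bar\nabla\phi\|^2\leq\E(\phi,\phi)/(\kappa v)$.
\end{proof}

\begin{thm}\label{thm3.3}
For every $\vt$ and all $s,\kappa>0$ with $v_\kappa>0$,
\begin{equation}\label{eq3.2}
f(\tau(s))\leq Q_\vt(s)\leq
\frac1{v_\kappa}\Bigl(\sqrt{F(v_\kappa)}+2\sqrt{s/\kappa}\Bigr)^2.
\end{equation}
\end{thm}

\begin{proof}
By Lemma~\ref{lem2.2} and the left continuity of $v_\kappa$, we may assume
that $\vt$ is discrete. The upper bound follows from
$\nu(\phi)=\mu(\nu_\kappa\phi)+\nu(\phi-\phi_\kappa)$ and Lemma~\ref{lem3.2}
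with $g=1$.

For the lower bound, put $k_i:=s/(s+\omega_i)$ and $\bar k_i:=1-k_i$. Then
$\vt_ik_i/s=\rho_i\bar k_i$ and $\tau:=\tau(s)=\sum_i\rho_i\bar k_i$. Define
\[
\eta:=\sum_i\rho_i\bar k_ik_i,\qquad W:=\sum_i\bar k_iX_i,\qquad Z:=h-W+\tau.
\]
We have $\nabla_iZ=k_i$, and $W$ has variance $\tau-\eta$. Let $\zeta$ be an
independent centered Gaussian variable of variance $\eta$. Then $Z+\zeta$ has
density $p_\tau$ under $\mu$ and density $\ell_\tau'p_\tau$ under $\nu$. We
set
\[
A(z):=E\ell_\tau'(z+\zeta),\qquad\phi_1:=A(Z).
\]
Then $\nu(\phi_1)=f(\tau)$ and $\|\phi_1\|_s^2=\|A(Z)\|^2+\eta\|A'(Z)\|^2$.
The Hermite expansion
$E\ell_\tau'(z+\zeta)^2=\sum_{j\geq0}\eta^jA^{(j)}(z)^2/j!$ now gives
\begin{equation}\label{eq3.3}
2\nu(\phi_1)-\|\phi_1\|_s^2
=f(\tau)+\sum_{j\geq2}\frac{\eta^j}{j!}\|A^{(j)}(Z)\|^2\geq f(\tau).
\end{equation}
We conclude by Theorem~\ref{thm2.3}.
\end{proof}

By \eqref{eq2.3} and the lower bound in \eqref{eq3.2}, every solution
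satisfies
\begin{equation}\label{eq3.4}
0<s\tau(s)\leq1-\alpha F(\tau(s)),\qquad s>0.
\end{equation}
The upper bound has the following consequence.

\begin{lemma}\label{lem3.4}
Consider a solution with $\alpha\leq\ad$, and let $\delta\in(0,1)$,
$s_0\leq1$. Suppose that $\tau(s_0)\geq\delta$ and that
$\alpha F\leq1-\delta$ on $[(1-\delta)\tau(s_0),\infty)$. Then
$D\geq c(\delta)s_0$ with $c(\delta)>0$.
\end{lemma}

\begin{proof}
Let $s_1\leq s_0$, $K>1$, $\kappa=s_1/K$ and $s_2=s_1/K^2$. We have
$\tau(s_1)\leq v_\kappa+\vt([0,\kappa))/s_1$. If the last term is at least
$\delta\tau(s_1)/4$, then
\[
\tau(s_2)\geq\vt([0,\kappa))/(2\kappa)\geq K\delta\tau(s_1)/8.
\]
Otherwise $v_\kappa\geq(1-\delta/4)\tau(s_1)$. Then \eqref{eq2.3},
\eqref{eq3.2} and $s_1\tau(s_1)\leq1$ give
\[
\frac{\tau(s_1)}{\tau(s_2)}\leq\frac1{K^2}
+\frac{(\sqrt{1-\delta}+2\sqrt{\ad/K})^2}{1-\delta/4}.
\]
For $K=K(\delta)$ large, $\tau(s_1)\leq(1-\delta/2)\tau(s_2)$ in both cases.
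Since $1-e^{-z}\geq z/(1+z)$, iteration yields
$\Delta(t)\geq\tau(1/t)\geq c(s_0t)^c$ for $t\geq1/s_0$, with $c=c(\delta)>0$.
Summing \eqref{eq2.4} and using Theorem~\ref{thm2.4}, we get
$m_\vt(\infty)\leq C(\delta)/s_0$. Finally,
$D=\lim_{s\to0}s\tau(s)=1/(1+\alpha m_\vt(\infty))$.
\end{proof}

\begin{thm}\label{thm3.5}
Consider any solution. If $\alpha<\ad$, then $D>0$. If $\alpha\geq\ad$, then
$\Delta(\infty)$ is the smallest root of $\alpha F=1$. In particular,
$\Delta(\infty)=\Dd$ for $\alpha=\ad$.
\end{thm}

\begin{proof}
The first assertion is Lemma~\ref{lem3.4} with $s_0=1$ and $\delta$ small. Let
$\alpha\geq\ad$. The function $\tau$ takes all values in $(0,\Delta(\infty))$,
so by \eqref{eq3.4} this interval contains no root. In particular,
$\Delta(\infty)<\infty$ and $\vt(\{0\})=0$. Letting $s\to0$ and then
$\kappa\to0$ in \eqref{eq2.3} and \eqref{eq3.2}, we obtain
$\alpha F(\Delta(\infty))\geq1$.
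\end{proof}

\section{Second order expansion of the energy}\label{sec4}

The lower bound in \eqref{eq3.2} involves the mean $\tau(s)$ of $\Delta$ at an
exponential time. In this section, we show that the next term is proportional
to its variance
\[
V(s):=\widetilde{\Delta^2}(s)-\tau(s)^2
=\iint\frac{s\,\vt(d\omega)\,\vt(d\omega')}{(s+\omega)(s+\omega')(s+\omega+\omega')}.
\]

\begin{thm}\label{thm4.1}
Let $0<\tau_0<\tau_1$. There are $\theta_0,C>0$ with the following property.
Let $\vt$ be any probability measure on $[0,\infty)$ and $\kappa_*\geq2s>0$.
Suppose that $\tau=\tau(s)\in(\tau_0,\tau_1)$ and
$\theta:=\tau(s)-\tau(\kappa_*)<\theta_0$. Then, with $V=V(s)$,
\begin{equation}\label{eq4.1}
\Bigl|Q_\vt(s)-f(\tau)-\tfrac12\Theta(\tau)V\Bigr|\leq
C\Bigl(\sqrt\theta\,V+\sqrt{Vs/\kappa_*}+s/\kappa_*\Bigr).
\end{equation}
\end{thm}

\begin{proof}
All quantities are weakly continuous in $\vt$, so we may assume that $\vt$ is
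discrete. We keep the notation from the proof of Theorem~\ref{thm3.3} and take
$\theta_0=\min(1,\tau_0/8)$. Constants depend only on $\tau_0,\tau_1$, and
$\mathrm{err}$ denotes the bracket on the right of \eqref{eq4.1}. Colons
denote Wick products under $\mathbf P$. Define
\[
K_{ij}:=\frac{s\,\bar k_i\bar k_j}{s+\omega_i+\omega_j},\qquad
W_2:=\sum_{i,j}K_{ij}\wick{X_iX_j},\qquad \chi:=\tfrac12A'',\qquad
\phi_2:=\chi(Z)W_2,
\]
and let $r:=\nu-(1+\LL/s)(\phi_1+\phi_2)$. Completing the square in
Theorem~\ref{thm2.3} gives
\begin{equation}\label{eq4.2}
Q_\vt(s)=2\nu(\phi_1)-\|\phi_1\|_s^2+\|(1+\LL/s)\phi_2+r\|_*^2,
\end{equation}
and $\|(1+\LL/s)\phi_2\|_*=\|\phi_2\|_s$. The Hermite expansions of
$\ell_\tau'''$ and $\ell_\tau''''$ show that
$\|A''(Z)\|^2=\Theta(\tau)+O(\eta)$, and that the sum in \eqref{eq3.3} is
$\frac12\Theta(\tau)\eta^2+O(\eta^3)$. In Step~1 we shall see that
$\eta\leq2\theta$ and $\eta^2\leq V$. So it suffices to prove
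\begin{equation}\label{eq4.3}
\|\phi_2\|_s^2=\tfrac12\Theta(\tau)(V-\eta^2)+O(\mathrm{err}),\qquad
\|r\|_*^2\leq C(\theta V+s/\kappa_*).
\end{equation}

\emph{Step} 1: \emph{preliminary estimates.} The function
\[
w(\kappa):=\sum_i\rho_i\bar k_i\frac\kappa{\kappa+\omega_i}
\]
is increasing and bounded by $\tau$. It satisfies $w(s)=\eta$ and
$w(\kappa_*)=\kappa_*\theta/(\kappa_*-s)\leq2\theta$. Using
$K_{ij}(1-\bar k_i\bar k_j)=\bar k_ik_i\bar k_jk_j$, we find
\begin{equation}\label{eq4.4}
\sum_jK_{ij}\rho_j=\bar k_ik_iw(s+\omega_i),\qquad
\sum_{i,j}K_{ij}\rho_i\rho_j=V,\qquad
\sum_{i,j}K_{ij}\bar k_i\bar k_j\rho_i\rho_j=V-\eta^2.
\end{equation}
For each $i$, either $w(s+\omega_i)\leq2\theta$ or $k_i\leq s/\kappa_*$.
Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq4.5}
J:=\sum_i\rho_i\bar k_ik_iw(s+\omega_i)^2\leq C(\theta V+s/\kappa_*),
\qquad V^2\leq\eta J.
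\end{equation}
Let $\kappa_j:=2^js$ and $g(t):=\sum_i\rho_i\bar k_ie^{-\omega_it}$. Then
$w(\kappa)=\kappa\hat g(\kappa)$ and $V=s\int_0^\infty e^{-st}g^2\,dt$. Since
$\hat g$ decreases and the Laplace transform is bounded on $L^2(0,\infty)$,
\begin{equation}\label{eq4.6}
\sum_{j\geq0}2^{-j}w(\kappa_j)^2\leq2s\int_{s/2}^\infty\hat g(\kappa)^2\,d\kappa\leq CV.
\end{equation}

We call a function $q$ on $\mathbb R$ \emph{admissible} if
$|q(z)|\leq C(1+|z|)^Ce^{-cz_+^2}$. The derivatives of $\ell_v$ in $u$ and
$v$ of any fixed positive order are admissible, uniformly for
$v\in[\tau_0/2,2\tau_1]$. So are $A$ and its derivatives. Let $s\leq\kappa\leq\kappa_*$.
Then $\tau-2w(\kappa)\leq v_\kappa\leq2\tau$, so $v_\kappa$ lies in this
interval. Let $q$ be admissible, let $\Xi$ be an affine function of $X$ with
bounded mean and variance, and let $P$ be a polynomial in $X$ of bounded
degree. Then
\begin{equation}\label{eq4.7}
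\|q(h+\Xi)P\|+\bigl\|\bigl(q(h+\Xi)P\,\nu\bigr)_\kappa\bigr\|
\leq C\|P\|_{L^2(\mathbf P)}.
\end{equation}
Indeed, $\int_0^\infty e^hq(h+x)^2\,dh\leq Ce^{C|x|}$, and
$\|(\psi\nu)_\kappa\|^2\leq\nu(\psi^2\nu_\kappa)$ by Jensen's inequality. It
remains to use H\"older's inequality and the equivalence of the moments of
Gaussian polynomials.

\emph{Step} 2: \emph{the norm of $\phi_2$.} Put
$\partial_W:=\sum_i\rho_i\bar k_i\partial_i$ and
$P:=W_2^2+s^{-1}\sum_i\vt_i(\partial_iW_2)^2$. Then
\[
\|\phi_2\|_s^2=\mu(\chi^2P)+2\mu(\chi\chi'W_2\,\partial_WW_2)
+\eta\,\mu((\chi')^2W_2^2),
\]
where $\chi,\chi'$ are evaluated at $Z$. By \eqref{eq4.4},
$\mathbf EP=2(V-\eta^2)$. Moreover, $\partial_WW_2=2\sum_id_iX_i$ with
$0\leq d_i\leq\bar k_ik_iw(s+\omega_i)$. Hence
\[
\mathbf E\,\partial_W^2P=8\sum_i\rho_id_i^2/k_i\leq8J,\qquad
0\leq\partial_W^4P\leq24V^2.
\]
By \eqref{eq4.7}, the last two terms of $\|\phi_2\|_s^2$ are
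$O(\sqrt{VJ}+\eta V)$. The first one is $\mathbf E[\Psi(W)P]$, where
$\Psi(x):=\int_0^\infty e^h\chi(h-x+\tau)^2\,dh$. Since $P$ is even and of
degree four, Gaussian integration by parts gives
\[
\mathbf E[\Psi(W)P]=\sum_{j=0,2,4}\frac1{j!}\,
\mathbf E\Psi^{(j)}(W)\;\mathbf E\,\partial_W^jP.
\]
The factors $\mathbf E\Psi^{(j)}(W)$ are bounded, and
$\mathbf E\Psi(W)=\frac14\Theta(\tau)+O(\eta)$. With \eqref{eq4.5}, this
proves the first part of \eqref{eq4.3}.

\emph{Step} 3: \emph{the slow part of $r$.} Fix $\kappa\in[s,\kappa_*]$, and
write $w=w(\kappa)$ and $v=v_\kappa$. We claim that
\begin{equation}\label{eq4.8}
\|r_\kappa\|\leq C(w^{3/2}+V).
\end{equation}
For a set $I$ of indices, let $\LL_I,W_I,\tau_I,\eta_I$ be the sums defining
$\LL,W,\tau,\eta$ restricted to $I$. By \eqref{eq2.6},
\begin{align}
s^{-1}\LL_I\,q(Z)&=q'(Z)(W_I-\tau_I)-\eta_Iq''(Z)-\tau_Iq'(Z)\nu,\label{eq4.9}\\
(1+\LL_I/s)\phi_2&=\chi S_I+W_2\,s^{-1}\LL_I\chi(Z)
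-\chi B_I(\mu+\nu)-2\chi'B_I',\label{eq4.10}
\end{align}
where
\begin{gather*}
S_I:=\sum_{i,j}K_{ij}\Bigl(1+\frac{\omega_i1_I(i)+\omega_j1_I(j)}s\Bigr)\wick{X_iX_j},\\
B_I:=\frac1s\sum_{i\in I}\vt_i\partial_iW_2,\qquad
B_I':=\frac1s\sum_{i\in I}\vt_ik_i\partial_iW_2.
\end{gather*}
In this step $I$ is the set of slow indices. For fast $i$ we have
$(\LL_i\phi)_\kappa=0$, so $\LL$ may be replaced by $\LL_I$ in $r_\kappa$.

Put $\beta:=\sum_{\mathrm{fast}}\rho_ik_i$. The numbers $\tau_I$, $\eta$ and
$\beta$ are at most $2w$, and
\[
\tau-v=\tau_I-\beta,\qquad
\eta+\sum_{\mathrm{fast}}\rho_ik_i^2=\eta_I+\beta,\qquad
z:=Z-u=\tau_I-W_I+\sum_{\mathrm{fast}}k_iX_i'.
\]
In particular, $z$ and $W_I$ are $O(\sqrt w)$ in $L^2(\mathbf P)$. Below,
$\ell',\ell'',\ell'''$ are the derivatives of $\ell_v$ at $u$, and errors are
measured in $L^2(\mu)$. All Taylor remainders, written in integral form, are
estimated by \eqref{eq4.7}. Since
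$\partial_v\ell_v'=\frac12\ell'''+\ell'\ell''$, we have
\[
A(Z)=\ell'+\ell''z+\tfrac12\ell'''(z^2+\eta)
+(\tau-v)\bigl(\tfrac12\ell'''+\ell'\ell''\bigr)+O(w^{3/2}).
\]
By Lemma~\ref{lem3.2}(i),
\[
z_\kappa=\tau_I-W_I+\beta\ell',\qquad
\ell'''(z^2)_\kappa=\ell'''\Bigl(W_I^2+\sum_{\mathrm{fast}}\rho_ik_i^2\Bigr)+O(w^{3/2}).
\]
The terms containing $\beta$ cancel, and we obtain
\[
(\phi_1)_\kappa=\ell'-\ell''W_I+\tau_I\ell''(1+\ell')
+\tfrac12\ell'''(W_I^2+\eta_I+\tau_I)+O(w^{3/2}).
\]
In the same way, \eqref{eq4.9} and $\nu_\kappa=\ell'$ give
\[
(s^{-1}\LL\phi_1)_\kappa=\ell''W_I-\tau_I\ell''(1+\ell')
-\ell'''(W_I^2+\eta_I)+O(w^{3/2}).
\]
The variance of $W_I$ is $\tau_I-\eta_I$. Therefore,
\begin{equation}\label{eq4.11}
\bigl(\nu-(1+\LL/s)\phi_1\bigr)_\kappa=\tfrac12\ell'''\,\wick{W_I^2}+O(w^{3/2}).
\end{equation}

We turn to \eqref{eq4.10}. Since $K_{ij}^2\leq\bar k_ik_i\bar k_jk_j$, we have
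$\mathbf EW_2^2\leq2\eta^2\leq2w^2$. The coefficients of $X_j$ in $B_I$ and
$B_I'$ lie between $0$ and $2\tau_I\bar k_j\kappa/(\kappa+\omega_j)$. So these
two forms are $O(w^{3/2})$ in $L^2(\mathbf P)$. By \eqref{eq4.7} and
\eqref{eq4.9}, the last three terms of \eqref{eq4.10} contribute $O(w^{3/2})$.
Next,
\[
S_I=\wick{W_I^2}+2\sum_{i\text{ slow},\,j\text{ fast}}S_{ij}X_iX_j
+\sum_{i,j\text{ fast}}K_{ij}\wick{X_iX_j},\qquad
0\leq S_{ij}\leq\frac{2\kappa\,\bar k_i\bar k_j}{\kappa+\omega_j}.
\]
Thus $S_I=O(w)$ in $L^2(\mathbf P)$, and replacing $\chi(Z)$ by
$\frac12\ell'''$ costs $O(w^{3/2})$. For fast $i,j$, Lemma~\ref{lem3.2}(i)
gives
\[
(X_j)_\kappa=\rho_j(1+\ell'),\qquad
(\wick{X_iX_j})_\kappa=\rho_i\rho_j\bigl((1+\ell')^2+\ell''\bigr).
\]
The mixed sum contributes $O(w^{3/2})$, because
$\sum_{j\text{ fast}}S_{ij}\rho_j\leq2\bar k_iw$. The last sum contributes
$O(V)$ by \eqref{eq4.4}. Hence
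\[
\bigl((1+\LL/s)\phi_2\bigr)_\kappa=\tfrac12\ell'''\,\wick{W_I^2}+O(w^{3/2}+V).
\]
Subtracting this from \eqref{eq4.11} proves \eqref{eq4.8}.

\emph{Step} 4: \emph{summation over the scales.} Let $j_*$ be the largest $j$
with $\kappa_j\leq\kappa_*$. For a test function $\phi$,
\begin{equation}\label{eq4.12}
r(\phi)=\mu(r_{\kappa_0}\phi)
+\sum_{j=1}^{j_*}\mu\bigl(r_{\kappa_j}(\phi-\phi_{\kappa_{j-1}})\bigr)
+r(\phi-\phi_{\kappa_{j_*}}).
\end{equation}
By Lemma~\ref{lem3.2}(ii),
\[
\sum_j\kappa_j\|\phi-\phi_{\kappa_j}\|^2
\leq\sum_i\rho_i\|\nabla_i\phi\|^2\sum_{j:\,\kappa_j\leq\omega_i}\kappa_j
\leq2\E(\phi,\phi).
\]
Hence, by \eqref{eq4.8} and \eqref{eq4.6}, the first two terms of
\eqref{eq4.12} are together bounded by
\[
C\Bigl(\sum_{j\leq j_*}2^{-j}\|r_{\kappa_j}\|^2\Bigr)^{1/2}\|\phi\|_s
\leq C(\theta V+V^2)^{1/2}\|\phi\|_s.
\]

For the last term, take $I$ to be the set of all indices in \eqref{eq4.9} and
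\eqref{eq4.10}, so that $S_I=\wick{W^2}$. We get $r=g_1\mu+g_2\nu$, where
$g_1$ and $g_2-1$ are finite sums of terms $q(Z)P$. Here $q$ and $q'$ are
admissible, and $P$ is a product of bounded constants, of $W_2$, and of linear
forms whose coefficients are $O(\bar k_i)$. This class is preserved by the
operator $\bar\nabla$ of Lemma~\ref{lem3.2}(iii) at level $\kappa_{j_*}$. By
\eqref{eq4.7} and Lemma~\ref{lem3.2}(ii), (iii),
\[
|r(\phi-\phi_{\kappa_{j_*}})|\leq C\sqrt{\E(\phi,\phi)/\kappa_*}
\leq C\sqrt{s/\kappa_*}\,\|\phi\|_s.
\]
In view of \eqref{eq4.5}, this proves the second part of \eqref{eq4.3}.
\end{proof}

\section{The critical exponents}\label{sec5}

In this section, we consider solutions $\Delta_n$ at densities
$\alpha_n=(1-\eps_n)\ad$, where $\eps_n\geq0$ and $\eps_n\to0$. We set
$x_n:=\Delta_n-\Dd$. By Theorem~\ref{thm2.4}, we may assume after passing to a
subsequence that $\vt_n$ converges to a solution at $\ad$. Then
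$x_n\to x_\infty$ locally uniformly. By Theorem~\ref{thm3.5}, $x_\infty<0$ and
$x_\infty(t)\to0$ as $t\to\infty$.

\subsection{The scaling equation}

\begin{lemma}\label{lem5.1}
There is a constant $c_0>0$ such that the following holds. If $s_n\to0$ and
$\tilde x_n(s_n)\to0$, then
\[
\lambda\,\widetilde{x_n^2}(s_n)-\tilde x_n(s_n)^2-c_0\eps_n
=o\bigl(\widetilde{x_n^2}(s_n)\bigr).
\]
\end{lemma}

\begin{proof}
At $\alpha=\ad$, \eqref{eq3.4} gives $\tilde x_\infty(s)^2\geq cs$ for small
$s$. Hence $x_\infty\notin L^2(0,\infty)$, since otherwise
$\tilde x_\infty(s)=o(\sqrt s)$ as $s\to0$. By Fatou's lemma,
$s_n=o(\widetilde{x_n^2}(s_n))$.

We apply Theorem~\ref{thm4.1} with $s=s_n$ and $\kappa_*$ fixed. Here
$\tau=\Dd+\tilde x_n$ and $V=\widetilde{x_n^2}-\tilde x_n^2$. The number
$\theta$ tends to $|\tilde x_\infty(\kappa_*)|$, which can be made arbitrarily
small. By \eqref{eq2.3}, we obtain
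\[
\frac{1-\alpha_nF(\tau)}\tau
=\frac{\ad\Theta(\Dd)}2\bigl(\widetilde{x_n^2}-\tilde x_n^2\bigr)
+o\bigl(\widetilde{x_n^2}\bigr).
\]
By Lemma~\ref{lem3.1}, the left-hand side equals
$(1+o(1))\bigl(\eps_n+\frac12\ad|F''(\Dd)|\,\tilde x_n^2\bigr)/\Dd$. In
particular, $\eps_n=O(\widetilde{x_n^2})$, and the assertion follows from
\eqref{eq3.1}.
\end{proof}

For a nondecreasing function $\xi$ on $(0,1]$, let $T(y)$ be the length of the
interval $\{t\in(0,1):\xi(1)-\xi(t)>y\}$. Define
\[
H[\xi]:=\operatorname{Leb}\bigl\{(y,y')\in(0,\infty)^2:T(y)+T(y')>1\bigr\}.
\]
This is an increasing functional of $\xi(1)-\xi$, homogeneous of degree two.

\begin{lemma}\label{lem5.2}
Let $t_n\to\infty$ and $x_n(t_n)\to0$. Put
$N_n^2:=\widetilde{x_n^2}(1/t_n)$. Along a subsequence,
$c_0\eps_n/N_n^2\to\sigma\in[0,\infty)$, and $x_n(t_n\,\cdot)/N_n$ converges
locally uniformly on $(0,\infty)$ to a strictly increasing concave function
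$\xi\in L^2_{\mathrm{loc}}[0,\infty)$. It satisfies
\begin{equation}\label{eq5.1}
(\xi*\xi)(t)=\int_0^t\bigl(\lambda\xi(u)^2-\sigma\bigr)\,du,\qquad t>0,
\end{equation}
and
\begin{equation}\label{eq5.2}
H[\xi]=(1-\lambda)\xi(1)^2+\sigma>0.
\end{equation}
\end{lemma}

\begin{proof}
For $t\leq1$, monotonicity and $x_\infty(\infty)=0$ give $x_n(t_nt)\to0$.
Concavity extends this to $t>1$, with a bound linear in $t$. Thus
$\tilde x_n(s/t_n)\to0$, and Lemma~\ref{lem5.1} applies at $s/t_n$ for every
$s>0$. The case $s=1$ shows that $\eps_n/N_n^2$ is bounded.

The functions $\xi_n:=x_n(t_n\,\cdot)/N_n$ are increasing and concave, and
$\int_0^\infty e^{-t}\xi_n^2\,dt=1$. So they are locally bounded on
$(0,\infty)$ and grow at most linearly, uniformly in $n$. A subsequence
converges locally uniformly to some $\xi\in L^2(e^{-t}\,dt)$. Then
$\tilde\xi_n(s)\to\tilde\xi(s)$ and
$\widetilde{\xi_n^2}(s)\to\widetilde{\xi^2}(s)+A_0s$, where $A_0\geq0$ is the
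mass of $\xi_n^2\,dt$ that concentrates at $0$. Lemma~\ref{lem5.1} gives
\[
\lambda\bigl(\widetilde{\xi^2}(s)+A_0s\bigr)=\tilde\xi(s)^2+\sigma,\qquad s>0.
\]
Since $\xi$ is square integrable near $0$, the right-hand side is $o(s)$ as
$s\to\infty$. Hence $A_0=0$. This proves \eqref{eq5.1} and $\xi\neq0$. As
$\lambda<1$, no nonzero constant solves \eqref{eq5.1}. The derivative of $\xi$
is completely monotone, being a limit of such functions. Therefore $\xi$ is
strictly increasing, and $H[\xi]>0$.

Let $g:=(\xi(1)-\xi)1_{(0,1)}=\int_0^\infty1_{(0,T(y))}\,dy$. As
$t\downarrow1$,
\[
(\xi*\xi)(t)=\xi(1)^2t-2\xi(1)\int_0^1g
+\iint\bigl(T(y)+T(y')-t\bigr)_+\,dy\,dy'+o(t-1).
\]
So the right derivative of $\xi*\xi$ at $1$ is $\xi(1)^2-H[\xi]$. Comparing
with \eqref{eq5.1}, we obtain \eqref{eq5.2}.
\end{proof}

For $p>-\frac12$, let $\Lambda(p):=\Gamma(1+p)^2/\Gamma(1+2p)$. This function
increases strictly from $0$ to $1$ on $(-\frac12,0]$ and decreases strictly to
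$0$ on $[0,\infty)$. Thus \eqref{eq1.3} determines $a$ and $b$, and
$\Lambda(p)>\lambda$ exactly for $-a<p<b$.

\begin{lemma}\label{lem5.3}
In the situation of Lemma~\ref{lem5.2}, let $p>-\frac12$, $p\neq0$ and
$p\,\xi(1)\geq0$.

\textup{(i)} If $p\in(-a,b)$, then $\xi(t)\geq\xi(1)t^p$ cannot hold for all
$t\in(0,1)$.

\textup{(ii)} If $p\notin[-a,b]$ and $\xi(t)\leq\xi(1)t^p$ for all
$t\in(0,1)$, then $\sigma>0$. In particular, $x_n(t_n)^2=O(\eps_n)$ along the
subsequence.
\end{lemma}

\begin{proof}
Applied to $\operatorname{sgn}(p)t^p$, the last computation in the previous
proof gives $H=1-\Lambda(p)$. In case (i), the inequality would imply
$H[\xi]\leq(1-\Lambda(p))\xi(1)^2$, contradicting \eqref{eq5.2}. In case (ii),
we get $H[\xi]\geq(1-\Lambda(p))\xi(1)^2$, that is,
$\sigma\geq(\lambda-\Lambda(p))\xi(1)^2$. If $\xi(1)=0$, then $\sigma>0$
directly by \eqref{eq5.2}.
\end{proof}

\subsection{Relaxation times and the diffusion constant}

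We denote by $t(y)$ the time at which $\Delta=\Dd+y$. We can now prove our
main result.

\begin{thm}\label{thm5.4}
Let $a,b,\gamma$ be given by \eqref{eq1.3} and \eqref{eq3.1}.

\textup{(i)} Every solution at $\alpha=\ad$ satisfies
$\Dd-\Delta(t)=t^{-a+o(1)}$ as $t\to\infty$.

\textup{(ii)} Take any solutions at $\alpha=(1-\eps)\ad$, and let
$\eps\downarrow0$. If $y=y(\eps)\to0$ and $y\geq\sqrt\eps$, then
\[
t(-y)=y^{-1/a}\eps^{o(1)},\qquad t(0)=\eps^{-1/(2a)+o(1)},\qquad
t(y)=y^{1/b}\eps^{-\gamma+o(1)}.
\]

\textup{(iii)} For the same solutions, $D=\eps^{\gamma+o(1)}$.
\end{thm}

\begin{proof}
It suffices to prove the assertions along sequences as at the beginning of
this section. We suppress the dependence of $t(\cdot)$ and $D$ on $n$.

\emph{Step} 1: \emph{approach to the plateau.} Let $y_n>0$, $y_n\to0$ and
$\eps_n=o(y_n^2)$. Then $t(-y_n)\to\infty$. We consider the function
$t^{-p}|x_n(t)|$ on $[1,t(-y_n)]$. Note that $x_n(t_n)\to0$ whenever
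$t_n\to\infty$ within these intervals.

For $p\in(-a,0)$, this function is bounded above uniformly in $n$. Otherwise
its maximum points $t_n$ tend to infinity along a subsequence. The limit $\xi$
of Lemma~\ref{lem5.2} then satisfies $\xi(t)\geq\xi(1)t^p$ on $(0,1)$, which
contradicts Lemma~\ref{lem5.3}(i).

For $p\in(-\frac12,-a)$, it is bounded away from zero. Otherwise its minimum
points $t_n$ tend to infinity along a subsequence, because $x_\infty<0$. Now
$\xi(t)\leq\xi(1)t^p$ on $(0,1)$, and Lemma~\ref{lem5.3}(ii) contradicts
$|x_n(t_n)|\geq y_n$.

Evaluating at the right endpoint and letting $p\to-a$, we obtain
\begin{equation}\label{eq5.3}
t(-y_n)=y_n^{-1/a+o(1)}.
\end{equation}
For a fixed solution with $\eps_n=0$, this proves (i). From now on,
$\eps_n>0$.

\emph{Step} 2: \emph{crossing the plateau.} For each $K>0$, the ratio
$t(K\sqrt{\eps_n})/t(-K\sqrt{\eps_n})$ is bounded. Otherwise, apply
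Lemma~\ref{lem5.2} at the geometric mean of these two times. The limit
satisfies $\xi^2\leq K^2\sigma/c_0$ on $(0,\infty)$. Dividing \eqref{eq5.1} by
$t$ and letting $t\to\infty$ gives $(1-\lambda)\xi(\infty)^2+\sigma=0$. So
$\sigma=0$ and $\xi=0$, a contradiction.

Choose $K_n\to\infty$ so slowly that both $K_n$ and the corresponding ratio
are $\eps_n^{o(1)}$. Put $y_n^0:=K_n\sqrt{\eps_n}$ and $t_n^0:=t(y_n^0)$. By
\eqref{eq5.3},
\begin{equation}\label{eq5.4}
t(y)=\eps_n^{-1/(2a)+o(1)}\qquad\text{uniformly for }|y|\leq y_n^0.
\end{equation}

\emph{Step} 3: \emph{departure from the plateau.} Let $y_n^0\leq y_n\to0$. We
consider the function $(x_n(t)/y_n^0)(t/t_n^0)^{-p}$ on $[t_n^0,t(y_n)]$.

For $p\in(0,b)$, it is bounded away from zero. Otherwise its minimum points
satisfy $t_n/t_n^0\to\infty$ along a subsequence. Then $\xi(t)\geq\xi(1)t^p$
on $(0,1)$, which contradicts Lemma~\ref{lem5.3}(i).

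For $p>b$, it is bounded above. Otherwise $x_n(t_n)/y_n^0\to\infty$ at its
maximum points, along a subsequence. For all $t\in(0,1)$ we have
$x_n(t_nt)\leq\max\{x_n(t_n)t^p,y_n^0\}$. Hence $\xi(t)\leq\xi(1)t^p$, and
Lemma~\ref{lem5.3}(ii) gives the contradiction $x_n(t_n)=O(\sqrt{\eps_n})$.

Letting $p\to b$, we get $t(y_n)=t_n^0(y_n/y_n^0)^{1/b}\eps_n^{o(1)}$.
Together with \eqref{eq5.3} and \eqref{eq5.4}, this proves (ii).

\emph{Step} 4: \emph{the diffusion constant.} Fix $y\in(0,1)$. By concavity,
$D\leq(\Dd+y)/t(y)$. On the other hand, $\tau(s)\geq(\Dd+y)e^{-st(y)}$. So
$\tau(s_0)\geq\Dd+y/2$ for $s_0=c(y)/t(y)$ with a suitable $c(y)>0$. By
Lemma~\ref{lem3.1}, the hypotheses of Lemma~\ref{lem3.4} hold with a $\delta$
that depends only on $y$. Therefore,
\[
\frac{c'(y)}{t(y)}\leq D\leq\frac{\Dd+1}{t(y)},
\]
where $c'(y)>0$ does not depend on $n$. Let $y_n\to0$ so slowly that $y_n$ and
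$c'(y_n)$ are $\eps_n^{o(1)}$. Then (iii) follows from (ii).
\end{proof}

\end{document}
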